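\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\He}{\mathrm H}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\RGG}{\mathrm{RGG}_q(n,d,p)}
\newcommand{\SRGG}{\mathrm{RGG}_{\Sp}(n,d,p)}
\newcommand{\bg}{\mathbf g}
\newcommand{\by}{\mathbf y}
\newcommand{\bY}{\mathbf Y}
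\newcommand{\bN}{\mathbf N}
\newcommand{\bS}{\mathbf S}

\title{Sharp Testing Thresholds for Random Toroidal and Spherical Graphs via Coordinate-Wise Interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the dimension at which a random geometric graph on the torus becomes indistinguishable from the Erd\H os--R\'enyi graph $G(n,p)$. For every fixed $L_q$-distance with $1\le q<\infty$, every dimension $d$ and every density $\alpha/n\le p\le1-\varepsilon$, the total variation distance between the two models has order $\min\{1,\sqrt{(np\log(1/p))^3/d}\}$, and signed triangles attain the threshold. This closes the gap between $n^3p^3$ and $n^3p^2$ left by Baguley, G\"obel, Pappik and Schiller [COLT'25], including all logarithmic factors.

We prove the same upper bound on the distance for the sphere. There the threshold was recently established for polynomially growing average degree by Du, Mao, Sun, Wu and Xu. Our bound covers the remaining densities. In particular, it proves the conjecture of Bubeck, Ding, Eldan and R\'acz that, at constant average degree, geometry is lost once $d\gg\log^3n$. The proof reveals the latent coordinates one at a time and bounds the effect of each coordinate by a sum over cycles, using information percolation.
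\end{abstract}

\section{Introduction}

Random geometric graphs (RGGs) model networks whose edges record the similarity of hidden feature vectors. One draws independent uniform points $x_1,\dots,x_n$ from a metric space and joins two of them if their distance is below a threshold, chosen so that each edge has probability $p$. We consider two spaces. The first is the torus $\T^d=(\R/\mathbb Z)^d$ with the distance $(\sum_{k=1}^d|x(k)-y(k)|_C^q)^{1/q}$, where $|u|_C$ is the distance from $u$ to the nearest integer. The second is the sphere $\Sp^{d-1}$ with the Euclidean distance. We denote the laws of the two graphs by $\RGG$ and $\SRGG$. For fixed $n$, both converge to $G(n,p)$ as $d\to\infty$ \cite{DGLU,FGKS}. The testing problem asks how large $d$ must be, in terms of $n$ and $p$, before no test can tell an RGG from $G(n,p)$.

On the sphere, Bubeck, Ding, Eldan and R\'acz \cite{BDER} located the threshold at $d\asymp n^3$ for constant $p$, and conjectured that it lies at $d\asymp\log^3n$ for $p=\alpha/n$. Following work of Brennan, Bresler and Nagaraj \cite{BBN}, Liu, Mohanty, Schramm and Yang \cite{LMSY} proved indistinguishability for $d=\tilde\Omega(n^3p^2)$ in general and for $d=\Omega(\log^{36}n)$ when $p=\alpha/n$. They also showed that signed triangles succeed for $d\ll(np\log(1/p))^3$, and proposed this as the threshold at all densities. In 2026 the threshold was confirmed for $p\gtrsim n^{-2/3}/\log n$ by Du, Mao, Sun, Wu and Xu \cite{Du1}, and independently for $n^{-1/5}\operatorname{polylog}n\le p\le1/3$ by Hunter, Milojevi\'c and Sudakov \cite{HMS}. The strongest result we know of is that of Du et al.\ \cite{Du2}, which covers $p\ge n^{-1+\gamma}$ for any fixed $\gamma>0$. This leaves average degree $n^{o(1)}$, and with it the conjecture of \cite{BDER}.

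Less is known on the torus. For fixed $q<\infty$, Bangachev and Bresler \cite{BB} proved indistinguishability when $p=1/2$ and $d=\tilde\omega(n^3)$. Baguley, G\"obel, Pappik and Schiller \cite{BGPS} treated $\alpha/n\le p\le1-\varepsilon$ by Edgeworth-style expansions. They showed that signed triangles succeed if $n^\gamma\le d\ll n^3p^3$, and that every test fails if $d\gg\max\{n\log n,\,n^3p^2\log^6n\}$. They left open the gap between these bounds, which is polynomial in $n$ as soon as $p$ is polynomially small.

\subsection{Our Results}

Throughout, $q\in[1,\infty)$ and $\alpha,\varepsilon>0$ are fixed, and we assume
\[
n\ge3,\qquad \frac\alpha n\le p\le1-\varepsilon .
\]
The constants $c,C$ and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $q,\alpha,\varepsilon$. We put
\[
L:=\log(e/p)\asymp\log(1/p),\qquad \delta:=\frac{(npL)^3}{d}.
\]

\paragraph{The threshold on the torus.}
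For a graph with adjacency matrix $A$, the signed triangle count of \cite{BDER} is $T:=\sum_{i<j<k}(A_{ij}-p)(A_{jk}-p)(A_{ik}-p)$.

\begin{theorem}\label{thm:torus}
For every $d\ge1$,
\[
\TV\big(\RGG,G(n,p)\big)\asymp\min\{1,\sqrt\delta\}.
\]
Moreover, thresholding $T$ distinguishes the two models with total error probability $O(\delta^{-1/6})$. In particular, the distance tends to $0$ if and only if $d\gg(np\log(1/p))^3$, and it tends to $1$ if $d\ll(np\log(1/p))^3$.
\end{theorem}

This strengthens both testing theorems of \cite{BGPS}. The dimension needed for indistinguishability drops by a factor of more than $1/p$; at constant average degree it drops from $n\log^6n$ to $\log^3n$. The range of the triangle test gains the factor $\log^3(1/p)$, and the assumption $d\ge n^\gamma$ is removed.

\paragraph{The threshold on the sphere.}
The method does not require a product space.

\begin{theorem}\label{thm:sphere}
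For every $d\ge2$, we have $\TV\big(\SRGG,G(n,p)\big)\lesssim\sqrt\delta$.
\end{theorem}

Signed triangles distinguish the spherical model from $G(n,p)$ when $\delta\to\infty$ \cite[Appendix~A]{LMSY}. Hence Theorem~\ref{thm:sphere} proves the conjecture of \cite{LMSY} in its whole range, and the case $p=\alpha/n$ is the conjecture of \cite{BDER}.

\subsection{Discussion and Outlook}

Some lower bound on $p$ is needed. For $d=1$ and $p=n^{-5/4}$ we have $\delta\to0$, but with high probability the toroidal graph contains a triangle and $G(n,p)$ does not.

Our upper bounds hold in Hellinger distance. We do not bound the relative entropy between the two models, as \cite{Du2} does in its range. We also do not compute the limiting distance when $\delta$ tends to a constant; for dense spherical graphs this regime is studied by Mao and Wee \cite{MW}. Finally, our constants depend on $q$, and we make no claim for $q=\infty$, where $4$-cycles outperform triangles \cite{BB}.

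\section{Technical Overview}

The arguments of \cite{BBN,LMSY,BGPS,Du1,Du2} reveal the graph one edge or one vertex at a time. To be sharp, such an argument has to control the posterior law of $n$ points in $d$ dimensions. We instead reveal the geometry one dimension at a time, so that each vertex carries a single unknown scalar.

\subsection{Revealing One Coordinate at a Time}

Let $\F_k$ be the $\sigma$-field generated by the first $k$ coordinates of all $n$ points, and let
\[
W^k_{ij}:=\P(ij\text{ is an edge}\mid\F_k).
\]
Let $P_k$ be the law of the graph whose edges, given $\F_k$, are \emph{independent} with probabilities $W_{ij}^k$. Then $P_0=G(n,p)$ and $P_d$ is the RGG. On the torus, this is Lindeberg's replacement scheme.

We compare $P_k$ with $P_{k+1}$ conditionally on $\F_k$. The first law is then a product measure, and the second is a mixture of product measures over the next coordinates $u_1,\dots,u_n$. In both spaces, averaging $W_{ij}^{k+1}$ over $u_j$ alone already gives $W^k_{ij}$. So the two conditional laws agree on every forest, and only cycles can separate them.

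\subsection{Main Technical Theorem---A Cycle Bound for the Relative Entropy}

We measure the strength of an edge by a strong data processing inequality with an additive error. Let $(\mathcal U,\mu)$ be a standard probability space, and write $I$ for mutual information in nats.

\begin{definition}[Weak channels]
Let $w:\mathcal U\to[0,1]$, let $V\sim\mu$, and let $A\sim\Ber(w(V))$ given $V$. For $\eta\in[0,1]$ and $\beta\ge0$, we call $w$ \emph{$(\eta,\beta)$-weak} if
\[
I(Z;A)\le\eta\min\{1,I(Z;V)\}+\beta
\]
for every $Z$ that is conditionally independent of $A$ given $V$.
\end{definition}

\begin{theorem}[Cycle bound]\label{thm:cycle}
For $i\ne j$ in $[n]$, let $w_{ij}:\mathcal U^2\to[0,1]$ satisfy $w_{ij}(u,v)=w_{ji}(v,u)$ and
\begin{equation}\label{eq:hom}
\int w_{ij}(u,v)\,\mu(dv)=p_{ij}\qquad\text{for all }u.
\end{equation}
Let $u_1,\dots,u_n$ be independent with law $\mu$. Let $P$ be the law of the graph whose edges $A_{ij}$ are conditionally independent with probabilities $w_{ij}(u_i,u_j)$, and let $Q=\bigotimes_{i<j}\Ber(p_{ij})$. Suppose that $w_{ij}(u,\cdot)$ is $(\eta_{ij}(u),\beta_{ij}(u))$-weak for all $i\neq j$ and $u$, and that $s_{ij}=s_{ji}\ge\|\eta_{ij}\|_{L^2(\mu)}$. Then
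\[
\KL(P\,\|\,Q)\le\sum_{\ell\ge3}\ \ell\sum_{i_1,\dots,i_\ell\textup{ distinct}}s_{i_1i_2}s_{i_2i_3}\cdots s_{i_\ell i_1}+2\sum_{i\ne j}\int\beta_{ij}\,d\mu .
\]
\end{theorem}

The proof compares a noisy edge with one that occasionally reveals its endpoint. This is the information percolation idea of Polyanskiy and Wu \cite{PW} and Abbe and Boix-Adser\`a \cite{AB}, which goes back to Evans and Schulman \cite{ES}. Those works bound the information between labels by a connection probability. Our version bounds the divergence of the whole graph, allows additive errors, and lets $\eta$ depend on the revealed label. The last two features are needed on the sphere.

\subsection{Applications to RGGs}

Define
\[
a:=p\sqrt{L/d},\qquad \sigma_m:=a\big(m^{-1/2}+\sqrt{L/d}\big).
\]
Informally, $a$ is the probability that a pair lies so close to the connection threshold that one coordinate decides the edge. The second factor in $\sigma_m$ is the damping caused by $m$ unrevealed coordinates. We will show that, with $m=d-k$ coordinates left, each edge of a cycle contributes $O(\sigma_m)$ on average. The step from $P_k$ to $P_{k+1}$ then has Hellinger length $O((n\sigma_m)^{3/2})$. Later steps are longer, but their sum is under control:
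\begin{equation}\label{eq:sum}
\sum_{m=1}^d(n\sigma_m)^{3/2}\lesssim(np)^{3/2}(L/d)^{3/4}\big(d^{1/4}+d\,(L/d)^{3/4}\big)\lesssim\sqrt\delta .
\end{equation}
In particular, $n\sigma_m\lesssim\delta^{1/3}$ for each $m\le d$. On the sphere, the last $O(\log(nd))$ coordinates are revealed in a single step. On the torus, the same interpolation also writes the expected signed weight of a triangle as a sum of nonnegative terms, which gives the matching lower bound.

\section{Preliminaries}

\subsection{Divergences and Parameters}

The Hellinger distance is given by $\He(P,Q)^2=\sum_x(\sqrt{P(x)}-\sqrt{Q(x)})^2\le2$. It is a metric, its square is jointly convex, and
\[
\He^2/2\le\TV\le\He,\qquad \He^2\le\KL .
\]
By the Cauchy--Schwarz inequality, every function $f$ satisfies
\begin{equation}\label{eq:hell}
|\E_Pf-\E_Qf|\le\He(P,Q)\sqrt{2\E_Pf^2+2\E_Qf^2}.
\end{equation}
We use $np\gtrsim1$ without comment. Considering $p\le n^{-1/2}$ and $p>n^{-1/2}$ separately gives
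\begin{equation}\label{eq:logs}
npL\gtrsim\log n,\qquad npL^2\gtrsim\log^2n .
\end{equation}

\subsection{Exponential Tilting on the Torus}\label{sec:tilt}

For $u\in\T$, let $g(u):=\frac1{q+1}-(2|u|_C)^q$. If $U$ is uniform, then $g(U)$ has mean zero and takes its values almost surely in an open interval $J\subset[-1,1]$ of length $1$, on which its density is at least $1/q$. Let $S_m$ be a sum of $m$ independent copies of $g(U)$, and let $\Psi_m(t):=\P(S_m\ge t)$. In $\RGG$, the pair $ij$ is an edge exactly when
\[
\sum_{k=1}^dg\big(x_i(k)-x_j(k)\big)\ge\tau,\qquad\text{where }\Psi_d(\tau)=p.
\]
Put $\Lambda(\theta):=\log\E e^{\theta g(U)}$ and $\psi(\theta):=\theta\Lambda'(\theta)-\Lambda(\theta)$. Under $\P_\theta$, the law of each summand is reweighted by $e^{\theta g-\Lambda(\theta)}$. The next three lemmas are standard estimates in the style of Esseen and of Bahadur and Ranga Rao \cite{BR}. We prove them in Appendix~\ref{app}.

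\begin{lemma}[Anticoncentration]\label{lem:anti}
Let $\ell\le4$. A sum of $m$ independent random vectors in $[-1,1]^\ell$, each with covariance at least $c\,\mathrm{Id}$, lies in any given unit cube with probability $O_c(m^{-\ell/2})$.
\end{lemma}

\begin{lemma}[Local and tail estimates]\label{lem:local}
Fix $K\ge1$, and allow constants to depend on $K$. Let $|\theta|\le K$, let $m$ exceed a sufficiently large constant, and put $t=m\Lambda'(\theta)$.
\begin{enumerate}
\item[(i)] If $J'$ is an interval of length $1/2$ within distance $K\sqrt m$ of $t$, then $\P_\theta(S_m\in J')\gtrsim m^{-1/2}$.
\item[(ii)] If $\theta\ge0$, then $\Psi_m(t)\asymp e^{-m\psi(\theta)}/(1+|\theta|\sqrt m)$. If $\theta\le0$, the same holds for $1-\Psi_m(t)$.
\end{enumerate}
\end{lemma}

From now on, $d_0$ denotes a sufficiently large constant.

\begin{lemma}[The tilt at the connection threshold]\label{lem:threshold}
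If $d\ge d_0$ and $L\le4d$, there is $\theta\ge0$ with
\[
\theta\lesssim\sqrt{L/d},\qquad|\tau-d\Lambda'(\theta)|\lesssim\sqrt d,\qquad e^{d\Lambda(\theta)-\theta\tau}\asymp p\sqrt L .
\]
\end{lemma}

\section{Proving the Cycle Bound}

\subsection{The Exploration Process}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
Pairs with $p_{ij}\in\{0,1\}$ are deterministic under both laws, so we discard them. For $S\subseteq[n]$, values $u_S$ and a set $F$ of pairs, define the bounded function
\[
D(S,u_S,F):=\KL\big(\mathrm{Law}(A_F\mid u_S)\,\big\|\,Q_F\big).
\]
Also let $c_{ij}(u,v):=\KL(\Ber(w_{ij}(u,v))\,\|\,\Ber(p_{ij}))$.

Take independent uniform variables $\xi_{ij}\in[0,1]$, one for each ordered pair, and call the arc $i\to j$ \emph{open} if $\xi_{ij}\le\eta_{ij}(u_i)$. We run a process that starts with $S=\emptyset$ and with $F$ the set of all pairs. It sees $u_j$ only when $j$ enters $S$, and it never looks at the graph. While $F\ne\emptyset$, it makes the first available move below, breaking ties by a fixed rule.
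\begin{enumerate}
\item[(a)] If some $ij\in F$ has both endpoints in $S$, delete it from $F$ and pay $c_{ij}(u_i,u_j)$.
\item[(b)] If some $ij\in F$ has $i\in S$ and $j\notin S$, delete it from $F$ and pay $\beta_{ij}(u_i)$. If $i\to j$ is open, add $j$ to $S$ as a child of $i$.
\item[(c)] Add a new vertex to $S$ as a root.
\end{enumerate}

\paragraph{The payments dominate the divergence.}
We claim that, at each move, the current value of $D$ is at most the payment plus the expected next value of $D$. In move (a) this is an equality, since $A_{ij}$ is independent of the other edges given $u_S$. In move (c) it follows from convexity of relative entropy.

For move (b), put $F'=F\setminus\{ij\}$ and condition on $u_S$. By \eqref{eq:hom}, $A_{ij}$ has law $\Ber(p_{ij})$. The chain rule therefore gives
\begin{align*}
D(S,u_S,F)&=D(S,u_S,F')+I(A_{F'};A_{ij}),\\
\E_{u_j}D(S\cup\{j\},u_{S\cup\{j\}},F')&=D(S,u_S,F')+I(A_{F'};u_j).
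\end{align*}
Given $u_j$, the edge $A_{ij}$ is independent of $A_{F'}$. Writing $\eta=\eta_{ij}(u_i)$, weakness of $w_{ij}(u_i,\cdot)$ yields
\[
D(S,u_S,F)\le(1-\eta)D(S,u_S,F')+\eta\,\E_{u_j}D(S\cup\{j\},u_{S\cup\{j\}},F')+\beta_{ij}(u_i),
\]
which is the claim. The process ends after at most $n+\binom n2$ moves. Since $D$ starts at $\KL(P\|Q)$ and ends at $0$, the divergence is at most the expected total payment.

\paragraph{Bounding the payments.}
Moves of type (b) cost at most $\sum_{i\ne j}\int\beta_{ij}\,d\mu$ in expectation. Taking $Z=V$ in the definition of weakness gives $\int c_{ij}(u,v)\mu(dv)\le\eta_{ij}(u)+\beta_{ij}(u)$. Splitting $c_{ij}$ proportionally, we write $c_{ij}=c'_{ij}+c''_{ij}$ with nonnegative parts such that
\[
\int c'_{ij}(u,v)\,\mu(dv)\le\eta_{ij}(u),\qquad\int c''_{ij}(u,v)\,\mu(dv)\le\beta_{ij}(u).
\]
In a move of type (a), name the endpoints so that $j$ entered $S$ after $i$. The parts $c''_{ij}$ again cost at most $\sum_{i\ne j}\int\beta_{ij}\,d\mu$ in expectation.

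It remains to bound the parts $c'_{ij}$. A root is added only when no pair of $F$ meets $S$. Hence, in a move of type (a), $i$ and $j$ belong to the same tree. Also $ij$ is not an edge of that tree, because tree edges have already been deleted. Let $i=i_1,\dots,i_\ell=j$ be the tree path, so that $\ell\ge3$, and let $r\ne j$ be its vertex closest to the root. All arcs of the path, directed away from $r$, are open. For a fixed path and a fixed choice of $r$, the expected payment is thus at most
\[
\E\Big[c'_{ij}(u_i,u_j)\prod_{x\to y}\eta_{xy}(u_x)\Big],
\]
with the product over these arcs. The variable $u_j$ occurs only in $c'_{ij}$, and integrating it out leaves at most $\eta_{ij}(u_i)$. Now $u_r$ occurs in two factors and every other remaining variable occurs in one. By independence and Cauchy--Schwarz, the expectation is at most $s_{i_1i_2}\cdots s_{i_\ell i_1}$. Summing over paths and over $r$ completes the proof.
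\end{proof}

\begin{corollary}[One interpolation step]\label{cor:step}
Let $k<k'$ and $\G\in\F_k$. Suppose that on $\G$, conditionally on $\F_k$, the laws $P_{k'}$ and $P_k$ are a pair $P,Q$ as in Theorem~\ref{thm:cycle}, with $\int\beta_{ij}\,d\mu\le\beta$ for all $i\neq j$. Suppose also that $\E[\one_\G\prod_{e\in\mathcal C}s_e]\le\sigma^\ell$ for every cycle $\mathcal C$ of each length $\ell\ge3$, where $n\sigma\le1/2$. Then
\[
\He(P_k,P_{k'})^2\lesssim(n\sigma)^3+n^2\beta+\P(\G^c).
\]
\end{corollary}

\begin{proof}
By joint convexity, the left side is at most the expected squared Hellinger distance between the conditional laws. Bound this by $2$ off $\G$ and by Theorem~\ref{thm:cycle} on $\G$, and use $\sum_{\ell\ge3}\ell(n\sigma)^\ell\lesssim(n\sigma)^3$.
\end{proof}

\subsection{Criteria for Weakness}

\begin{lemma}\label{lem:weak}
Let $w:\mathcal U\to[0,1]$ have mean $\bar w$, and put $v=\bar w(1-\bar w)$ and $\Delta=\sup w-\inf w$.
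\begin{enumerate}
\item[(i)] The function $w$ is $(1,0)$-weak, $(0,2\sqrt{\bar w})$-weak and $(\Delta,0)$-weak.
\item[(ii)] Suppose that $v>0$ and $w=w_1+w_2$, where $\log\E e^{\lambda(w_1-\E w_1)}\le\nu\lambda^2/2$ for all $\lambda\in\R$. Then $w$ is $(\min\{1,4\nu/v\},\,2\E w_2^2/v)$-weak. In particular, $w$ is $(\min\{1,\Delta^2/v\},0)$-weak.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The quantity $I(Z;A)$ is at most $I(Z;V)$ and at most the entropy of $A$, which is bounded by $\min\{1,2\sqrt{\bar w}\}$. This gives the first two claims. For the third, generate $A$ by tossing an independent coin. With probability $\Delta$ use the channel $(w-\inf w)/\Delta$, and otherwise output an independent bit of the appropriate bias. Revealing the coin can only increase the mutual information, and the first claim applies to the rescaled channel.

(ii) Bounding relative entropy by $\chi^2$-divergence,
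\[
I(Z;A)\le\frac{\Var\E[w(V)\mid Z]}v\le\frac{2\Var\E[w_1(V)\mid Z]+2\E w_2^2}v .
\]
The last variance is at most $\Var w_1\le\nu$. It is also at most $2\nu I(Z;V)$. Indeed, as in \cite{BG}, the variational formula for relative entropy gives $\lambda\int w_1\,d(\mu'-\mu)\le\KL(\mu'\|\mu)+\nu\lambda^2/2$ for every law $\mu'$ and every $\lambda$. Hence $(\int w_1\,d(\mu'-\mu))^2\le2\nu\KL(\mu'\|\mu)$, and we take $\mu'=\mathrm{Law}(V\mid Z)$. For the final claim, take $w_2=0$ and $\nu=\Delta^2/4$, by Hoeffding's lemma.
\end{proof}

\section{Application 1: Indistinguishability on the Torus}\label{sec:torus}

Fix $0\le k<d$ and put $m=d-k$. Let $t_{ij}:=\tau-\sum_{h\le k}g(x_i(h)-x_j(h))$ and $u_i:=x_i(k+1)$. Then
\[
W_{ij}^k=\Psi_m(t_{ij}),\qquad W_{ij}^{k+1}=\Psi_{m-1}\big(t_{ij}-g(u_i-u_j)\big).
\]
Since $u-u_j$ is uniform for every $u$, condition \eqref{eq:hom} holds given $\F_k$.

\subsection{The Strength of One Edge}

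Put $\omega(t):=m^{-1/2}+|t|/m$.

\begin{lemma}\label{lem:edge}
For all $t$ and $u$, the function $w(v)=\Psi_{m-1}(t-g(u-v))$ is $(\eta,0)$-weak with
\[
\eta\le s(t):=C\,\E\big[\one\{|S_{m-1}-t|\le1\}\,\omega(S_{m-1})\big].
\]
\end{lemma}

\begin{proof}
Here $\bar w=\Psi_m(t)$ and $\Delta\le\P(|S_{m-1}-t|\le1)$. Also $\omega(t)\le2\omega(t')$ whenever $|t-t'|\le1$. It therefore suffices to obtain $\eta\lesssim\Delta\,\omega(t)$.

If $m$ is bounded or $|t|\ge cm$, then $\omega(t)\gtrsim1$ and Lemma~\ref{lem:weak}(i) applies. Otherwise, for $c$ small enough, $t=m\Lambda'(\vartheta)$ with $|\vartheta|\le1$ and $|\vartheta|\asymp|t|/m$. Tilting by $\vartheta$ and applying Lemma~\ref{lem:anti},
\[
\Delta\le\P(|S_m-t|\le2)\lesssim e^{-m\psi(\vartheta)}m^{-1/2}.
\]
By Lemma~\ref{lem:local}(ii), used at $\vartheta$ for one tail and at $0$ for the other, $\bar w(1-\bar w)\gtrsim e^{-m\psi(\vartheta)}/(1+|\vartheta|\sqrt m)$. So $\Delta/(\bar w(1-\bar w))\lesssim\omega(t)$, and Lemma~\ref{lem:weak}(ii) applies.
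\end{proof}

\subsection{Averaging over a Cycle}\label{sec:hybrid}

For $\ell\in\{3,4\}$ and independent uniform $U_1,\dots,U_\ell\in\T$, let
\[
\bg:=\big(g(U_1-U_2),\dots,g(U_\ell-U_1)\big).
\]
Any $\ell-1$ entries of $\bg$ are independent. For $\ell=1$, which stands for a single edge, let $\bg=g(U)$. Let $\bY$ be a sum of $k$ independent copies of $\bg$. Independently, let $\bN$ have $\ell$ independent entries distributed as $S_{m-1}$. Thus $\bS_k:=\bY+\bN$ is a sum of $d-1$ independent vectors. Let $\mathcal B$ be the event that every entry of $\bS_k$ lies in $[\tau-1,\tau+1]$.

Suppose that $d\ge d_0$ and $L\le4d$, and take $\theta=O(1)$ from Lemma~\ref{lem:threshold}. Under $\P_\theta$, reweight each of the $d-1$ vectors in proportion to the exponential of $\theta$ times the sum of its entries. Each reweighting has density bounded below, so the tilted covariances are at least $c\,\mathrm{Id}$. Let $\Lambda_\ell$ be the logarithmic moment generating function of the sum of the entries of $\bg$. By pairwise independence, $\Lambda_\ell$ and $\ell\Lambda$ agree to second order at $0$. Hence
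\begin{equation}\label{eq:taylor}
\Lambda_\ell(\theta)=\ell\Lambda(\theta)+O(\theta^3),\qquad\Lambda_\ell'(\theta)=\ell\Lambda'(\theta)+O(\theta^2).
\end{equation}
By Lemma~\ref{lem:threshold}, on $\mathcal B$ we have
\begin{equation}\label{eq:density}
\frac{d\P}{d\P_\theta}=\exp\Big(k\Lambda_\ell(\theta)+(m-1)\ell\Lambda(\theta)-\theta\sum_e\bS_k(e)\Big)\asymp(p\sqrt L)^\ell\,e^{k(\Lambda_\ell(\theta)-\ell\Lambda(\theta))}.
\end{equation}

\begin{lemma}\label{lem:box}
If $d\ge\max\{d_0,L^3\}$ and $\ell\in\{1,3,4\}$, then
\[
\P(\mathcal B)\lesssim a^\ell\qquad\text{and}\qquad\E\Big[\one_{\mathcal B}\prod_e\omega(\bN(e))\Big]\lesssim\sigma_m^\ell .
\]
\end{lemma}

\begin{proof}
We have $k\theta^3\lesssim\sqrt{L^3/d}\le1$, so the density \eqref{eq:density} is $O((p\sqrt L)^\ell)$. Lemma~\ref{lem:anti} gives $\P_\theta(\mathcal B)\lesssim d^{-\ell/2}$, which proves the first bound.

For the second, split the summands of $\bN$ as evenly as possible into two groups, with sums $\bN'$ and $\bN''$. Then
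\[
\prod_e\omega(\bN(e))\lesssim m^{-\ell/2}+m^{-\ell}\big(|\bN'|^\ell+|\bN''|^\ell\big).
\]
After conditioning on either group, at least $d/2-1$ independent summands of $\bS_k$ remain. So $\mathcal B$ still has tilted probability $O(d^{-\ell/2})$. Since $\E_\theta|\bN'|^\ell+\E_\theta|\bN''|^\ell\lesssim(\sqrt m+m\theta)^\ell$, the expectation in question is at most a constant times $(p\sqrt L)^\ell d^{-\ell/2}(m^{-1/2}+\theta)^\ell\lesssim\sigma_m^\ell$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:torus}]
We prove the stronger statement
\begin{equation}\label{eq:upper}
\He\big(\RGG,G(n,p)\big)\lesssim\sqrt\delta .
\end{equation}
We may assume that $\delta$ is below a small constant. As $d\ge(\alpha L)^3/\delta$, this ensures $d\ge\max\{d_0,L^3\}$.

Take $s_{ij}=s(t_{ij})$ from Lemma~\ref{lem:edge}. Along a cycle, the vector $(t_e)_e$ has the law of $(\tau-\bY(e))_e$. So Lemma~\ref{lem:box} gives $\E\prod_es_e\lesssim\sigma_m^\ell$ for a single edge and for cycles of length $3$ and $4$.

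For longer cycles, note that $s_{ij}$ is a bounded, even, nonnegative function of the difference of two uniform points of $\T^k$. Its Fourier coefficients $\hat s(\xi)$ are real and satisfy $|\hat s(\xi)|\le\hat s(0)$. A cycle of length $\ell\ge5$ therefore has
\[
\E\prod_es_e=\sum_\xi\hat s(\xi)^\ell\le\hat s(0)^{\ell-4}\sum_\xi\hat s(\xi)^4\le(C\sigma_m)^\ell .
\]
Since $n\sigma_m\lesssim\delta^{1/3}$ is small, Corollary~\ref{cor:step} gives $\He(P_k,P_{k+1})\lesssim(n\sigma_m)^{3/2}$. Now \eqref{eq:upper} follows from the triangle inequality and \eqref{eq:sum}.
\end{proof}

\section{Application 2: Optimality of Signed Triangles on the Torus}

In this section $P=\RGG$ and $Q=G(n,p)$.

\subsection{The Signed Weight of Short Cycles}

Let $\sw_\ell:=\E_P\prod_e(A_e-p)$, where the product runs over a fixed cycle of length $\ell$. Put $\varrho:=\sw_3/p^3$.

\begin{lemma}\label{lem:sw}
For all $d\ge1$, we have $\varrho\gtrsim\min\{\sqrt{L^3/d},\sqrt L\}$. If $d\ge\max\{d_0,L^3\}$, then $\varrho\asymp\sqrt{L^3/d}$ and $\sw_4\lesssim p^4L^2/d$.
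\end{lemma}

\begin{proof}
The edges of a forest are independent. As observed in \cite{BGPS}, this implies that $\sw_\ell$ is the probability of the cycle minus $p^\ell$. Replacing one dimension at a time gives
\begin{equation}\label{eq:tele}
\sw_\ell=\sum_{k=0}^{d-1}\E\,\Gamma_\ell(\tau\one-\bS_k),\qquad\Gamma_\ell(\by):=\P\big(\bg(e)\ge\by(e)\ \forall e\big)-\prod_e\P\big(g(U)\ge\by(e)\big).
\end{equation}
The function $\Gamma_\ell$ vanishes outside $J^\ell$, because any $\ell-1$ entries of $\bg$ are independent. Hence Lemma~\ref{lem:box} gives $|\sw_\ell|\lesssim da^\ell$ for $d\ge\max\{d_0,L^3\}$. This proves both upper bounds.

Next we show that $\Gamma_3>0$ on $J^3$; a related monotonicity argument determines the sign of the third cumulant in \cite{BGPS}. For $\by\in J^3$, the three events say that the three circular distances are at most some $r_1,r_2,r_3\in(0,1/2)$. Let $\phi(u)$ be the length of the overlap of two arcs of radii $r_1,r_2$ centered at $0$ and $u$. Then $\Gamma_3(\by)$ is the covariance of $\phi(U)$ and $\one\{|U|_C\le r_3\}$. The function $\phi$ is continuous and nonincreasing in $|u|_C$. It is not constant, since $\phi(0)=2\min\{r_1,r_2\}>4r_1r_2=\E\phi(U)$. So the covariance is positive.

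It follows that all terms in \eqref{eq:tele} are nonnegative for $\ell=3$. By continuity, $\Gamma_3\ge c$ on $J_0^3$, where $J_0$ is the closed middle half of $J$. Integrating $\Gamma_3\ge0$ against $\prod_e\theta e^{\theta\by(e)}$ also shows that $\Lambda_3(\theta)\ge3\Lambda(\theta)$ for $\theta\ge0$. We now prove the lower bound in three cases.

\emph{Case 1: $L\le4d$ and $d\ge d_0$.} Let $k\le k_*:=\frac12\min\{d,d^{3/2}/L\}$, and use the tilt of Section~\ref{sec:hybrid}. By symmetry and \eqref{eq:taylor}, each entry of $\bY$ has tilted mean $k\Lambda'(\theta)+O(k\theta^2)=k\Lambda'(\theta)+O(\sqrt d)$ and variance at most $d$. So with tilted probability at least $1/2$, all three numbers $\tau-\bY(e)$ are within $O(\sqrt d)$ of $(m-1)\Lambda'(\theta)$. Since $m\ge d/2$, Lemma~\ref{lem:local}(i) applies to the independent entries of $\bN$ and gives $\P_\theta(\tau\one-\bS_k\in J_0^3)\gtrsim d^{-3/2}$. By \eqref{eq:density} and $\Lambda_3\ge3\Lambda$, the $k$-th term of \eqref{eq:tele} is $\gtrsim a^3$. Thus $\sw_3\gtrsim k_*a^3$, which is the claim.

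\emph{Case 2: $L\le4d$ and $d<d_0$.} There are finitely many such $d$, and for each of them $p$ ranges over a compact subset of $(0,1)$. The term $k=0$ of \eqref{eq:tele} is positive and continuous in $p$. So $\varrho\gtrsim1$.

\emph{Case 3: $L>4d$.} A ball with half the connection radius has volume at least $2^{-d}p$. If $x_2$ and $x_3$ lie in this ball around $x_1$, then the three points form a triangle. Hence $1+\varrho\ge4^{-d}/p=4^{-d}e^{L-1}\ge e^{L/3}$, and $\varrho\ge L/3$.
\end{proof}

\subsection{Bounding the Variance}

\begin{lemma}\label{lem:var}
For all $d\ge1$,
\[
\Var_PT+\Var_QT\lesssim(\delta^{-1}+\delta^{-1/6})(\E_PT)^2.
\]
If $\delta$ is below a small constant, then $\hat T:=T/\sqrt{\Var_QT}$ satisfies $\E_P\hat T\asymp\sqrt\delta$ and $\E_P\hat T^2\le1+C\sqrt\delta$.
\end{lemma}

\begin{proof}
We have $\E_QT=0$, $\Var_QT=\binom n3p^3(1-p)^3$ and $\E_PT=\binom n3p^3\varrho$. By translation invariance, triangles sharing at most one vertex are independent under $P$. Let $\pi\in[0,p]$ be the probability, given $x_1$ and $x_2$, that a third vertex is adjacent to both. Using $(A_e-p)^2=p(1-p)+(1-2p)(A_e-p)$ for the diagonal terms, we get
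\begin{equation}\label{eq:var}
\Var_PT\le\Var_QT+\tbinom n3p^3\varrho+n^4\kappa,\qquad\kappa:=\E\big[(A_{12}-p)^2(\pi-p^2)^2\big].
\end{equation}
We bound $\kappa$ in two ways:
\[
\kappa\le\E(\pi-p^2)^2=\sw_4,\qquad\kappa\le\E\big[(A_{12}+p^2)(p\pi+p^4)\big]\lesssim p^4(1+\varrho).
\]
The ratio of $\Var_PT+\Var_QT$ to $(\E_PT)^2$ is at most a constant times
\[
\frac{1+\varrho}{(np)^3\varrho^2}+\frac\kappa{n^2p^6\varrho^2}.
\]
Note that $npL\ge\delta^{1/3}$. If $d\ge\max\{d_0,L^3\}$, then Lemma~\ref{lem:sw} and the first bound on $\kappa$ show that this expression is $\lesssim\delta^{-1}+1/((np)^2L)\lesssim\delta^{-1}+\delta^{-1/3}$. Otherwise $\varrho\gtrsim1$, and the second bound on $\kappa$ shows that it is $\lesssim1/((np)^2\varrho)$, where
\[
(np)^2\varrho\gtrsim\min\{\sqrt\delta,\sqrt{npL}\}\ge\min\{\delta^{1/2},\delta^{1/6}\}.
\]
This proves the first claim. For small $\delta$ we are in the first case. Then $\E_P\hat T\asymp(np)^{3/2}\varrho\asymp\sqrt\delta$, and \eqref{eq:var} gives $\E_P\hat T^2\le1+C(\varrho+npL^2/d+\delta)\le1+C\sqrt\delta$.
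\end{proof}

\begin{proof}[Proof of the remaining claims of Theorem~\ref{thm:torus}]
Declare the graph geometric if $T\ge\E_PT/2$. By Chebyshev's inequality and Lemma~\ref{lem:var}, the total error is $O(\delta^{-1/6})$ for $\delta\ge1$. For $\delta<1$ that bound is trivial.

It remains to bound $\TV(P,Q)$ from below. Let $\delta_1>0$ be a small constant. If $\delta\ge\delta_1$, then $\E_PT^2+\E_QT^2\lesssim(\E_PT)^2$. So \eqref{eq:hell} gives $\He(P,Q)\gtrsim1$, and hence $\TV(P,Q)\gtrsim1$.

Now let $\delta<\delta_1$. We first note that $\E_Q\hat T^4\lesssim1$. Indeed, four triangles contribute only if they cover each of their edges at least twice. Their union then has $e\le6$ edges and $v\le e$ vertices, so each isomorphism type contributes $O(n^vp^e)=O((np)^6)$ to $\E_QT^4$.

For $M\ge1$, let $\hat T_M$ be $\hat T$ clipped to $[-M,M]$, and put $R=\hat T-\hat T_M$. Then $R^2\le\hat T^2-\hat T_M^2\le\hat T^4/M^2$. This gives $\E_QR^2\le1-\E_Q\hat T_M^2\lesssim M^{-2}$. By Lemma~\ref{lem:var} and \eqref{eq:upper},
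\[
\E_PR^2\le1+C\sqrt\delta-\E_Q\hat T_M^2+M^2\,\TV(P,Q)\lesssim M^{-2}+M^2\sqrt\delta .
\]
Applying \eqref{eq:hell} to $R$ and using \eqref{eq:upper} again,
\[
c\sqrt\delta\le\E_P\hat T-\E_Q\hat T\le2M\,\TV(P,Q)+C\sqrt\delta\,\big(M^{-1}+M\delta^{1/4}\big).
\]
Choose $M$ large and then $\delta_1$ small, so that the last term is at most $c\sqrt\delta/2$. Then $\TV(P,Q)\gtrsim\sqrt\delta$.
\end{proof}

\section{Application 3: Indistinguishability on the Sphere}

We now prove Theorem~\ref{thm:sphere}. In this section $\Psi_m(t):=\P(\zeta(1)\ge t)$ for $\zeta$ uniform on $\Sp^{m-1}$, and $ij$ is an edge when $\langle x_i,x_j\rangle\ge\tau$, where $\Psi_d(\tau)=p$. Put
\[
B:=\sqrt{120\log(nd)},\qquad\beta_0:=(nd)^{-10},\qquad m_0:=\lceil K_1B^2\rceil,
\]
where $K_1\ge100$ is an absolute constant chosen below. We may assume that $\delta$ is below a small constant. Then $d$ is large, and by \eqref{eq:logs},
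\begin{equation}\label{eq:range}
L\le d^{1/3},\qquad B^2\le d^{1/3},\qquad m_0\le d/2 .
\end{equation}

We use the following standard facts about $\zeta$, for $m\ge4$; see \cite{Led}.
\begin{itemize}
\item The projection of $\zeta$ onto a subspace of dimension $j\in\{1,2\}$ has density $\asymp m^{j/2}(1-|\xi|^2)^{(m-j-2)/2}$ on the unit ball. This is $\lesssim m^{j/2}e^{-m|\xi|^2/2}$.
\item For every vector $y$, we have $\E e^{\langle y,\zeta\rangle}\le e^{|y|^2/(2m)}$. Hence $\Psi_m(t)\le e^{-mt^2/2}$ for $t\ge0$.
\item A $\lambda$-Lipschitz function of $\zeta$ is subgaussian with variance proxy $O(\lambda^2/m)$.
\end{itemize}
Integrating the density of $\zeta(1)$ over $[t,t+\frac14(\sqrt m+mt)^{-1}]$ gives
\begin{equation}\label{eq:mills}
\Psi_m(t)\gtrsim\frac{e^{-m(t^2+t^4)/2}}{1+\sqrt m\,t}\qquad(0\le t\le1/2).
\end{equation}
The tail bound and $p\le1-\varepsilon$ give the first estimate below. The second follows from \eqref{eq:mills} and $d\tau^4\lesssim1$ when $\tau\ge0$, and from $p\ge1/2$ when $\tau<0$:
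\begin{equation}\label{eq:tau}
|\tau|\lesssim\sqrt{L/d},\qquad e^{-d\tau^2/2}\lesssim p\sqrt L .
\end{equation}

Fix $k$ with $m=d-k\ge m_0$. Write $x_i=(y_i,r_i\zeta_i)$, where $y_i\in\R^k$ and $r_i=\sqrt{1-|y_i|^2}$. The $\zeta_i$ are independent and uniform on $\Sp^{m-1}$, and they are independent of $\F_k$. The pair $ij$ is an edge exactly when
\[
\langle\zeta_i,\zeta_j\rangle\ge t_{ij}:=\frac{\tau-\langle y_i,y_j\rangle}{r_ir_j}.
\]

\subsection{The Strength of One Edge}

Let $u_i=\zeta_i(1)$, and let $\mu$ be its law. Then $W^k_{ij}=\Psi_m(t_{ij})$ and $W_{ij}^{k+1}=w_{t_{ij}}(u_i,u_j)$, where
\[
w_t(u,v):=\Psi_{m-1}\Big(\frac{t-uv}{\sqrt{(1-u^2)(1-v^2)}}\Big).
\]
By rotation invariance, $\langle\zeta_i,\zeta_j\rangle$ is independent of $\zeta_i$. Hence $\int w_t(u,v)\mu(dv)=\Psi_m(t)$, which is \eqref{eq:hom}.

\begin{lemma}\label{lem:sedge}
For every $t\in\R$, the function $w_t(u,\cdot)$ is $(\eta(u),\beta(u))$-weak, where
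\[
\int\beta\,d\mu\lesssim\beta_0,\qquad\|\eta\|_{L^2(\mu)}\lesssim\frac{1+\sqrt m\,|t|}m\exp\Big(-\frac{mt^2}2+CB^2t^2\Big).
\]
The constants here are absolute and do not depend on $K_1$.
\end{lemma}

\begin{proof}
Since $1-w_t(u,v)=w_{-t}(u,-v)$, we may assume $t\ge0$. Put $\epsilon=B/\sqrt m\le1/10$. If $t>\epsilon$ or $|u|>\epsilon$, take $\eta(u)=0$ and $\beta(u)=2\sqrt{\Psi_m(t)}$, by Lemma~\ref{lem:weak}(i). These cases contribute $O(e^{-B^2/4})$ to $\int\beta\,d\mu$.

Now let $t,|u|\le\epsilon$, and put $z=\sqrt m\,|u|$. Let $w_1(v)$ be the value of $w_t(u,\cdot)$ at $v$ clipped to $[-2\epsilon,2\epsilon]$, and let $w_2=w_t(u,\cdot)-w_1$. Then $\E w_2^2\le2e^{-2B^2}$, while $e^{-B^2}\lesssim\Psi_m(t)\le1/2$ by \eqref{eq:mills}. So the additive error in Lemma~\ref{lem:weak}(ii) is $O(e^{-B^2})$.

For $|v|\le2\epsilon$, the argument $\xi$ of $\Psi_{m-1}$ in the definition of $w_t$ satisfies
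\[
\xi^2\ge(t-uv)^2\ge t^2-\frac{4Btz}m,\qquad\Big|\frac{\partial\xi}{\partial v}\Big|=\frac{|tv-u|}{(1-u^2)^{1/2}(1-v^2)^{3/2}}\lesssim\frac{z+Bt}{\sqrt m}.
\]
By the density bound, $w_1$ is Lipschitz with constant $\lambda\lesssim(z+Bt)e^{-mt^2/2+2Btz}$. Lemma~\ref{lem:weak}(ii), \eqref{eq:mills} and $mt^4\le B^2t^2$ now give
\[
\eta(u)\lesssim\frac{\lambda^2}{m\Psi_m(t)}\lesssim\frac{1+\sqrt m\,t}m\,e^{-mt^2/2+B^2t^2}\,(z+Bt)^2e^{4Btz}.
\]
Finally, $\E e^{hz}\le2e^{h^2/2}$ for $h\ge0$. Hence $\E[(z+Bt)^4e^{8Btz}]\lesssim\E e^{Bt+(1+8Bt)z}\lesssim e^{CB^2t^2}$.
\end{proof}

\subsection{Averaging over a Cycle}

Call the pair $(y_i,y_j)$ \emph{good} if
\[
\Big|\frac dm\,r_i^2-1\Big|\le\frac B{\sqrt m},\qquad\Big|\frac dm\,r_j^2-1\Big|\le\frac B{\sqrt m},\qquad|\langle y_i,y_j\rangle|\le\frac B{\sqrt d}.
\]
Let $\G\in\F_k$ be the event that all pairs are good. For $0<\epsilon\le1$, we have $\P(|\frac dmr_i^2-1|>\epsilon)\le2e^{-m\epsilon^2/12}$ by \cite[Lemma~2.2]{DG}. Together with the tail bound on $\Sp^{d-1}$, this gives $\P(\G^c)\lesssim n^2\beta_0$.

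\begin{lemma}\label{lem:scycle}
Let $\varphi:\R\to[0,\infty)$. Put $\|\varphi\|_*=\|\varphi\|_\infty$ if $k<d/2$, and $\|\varphi\|_*=\sqrt d\,\|\varphi\|_{L^1(\R)}$ otherwise. Define
\begin{equation}\label{eq:envelope}
s(y,y'):=\one\{(y,y')\text{ is good}\}\,\exp\Big(\frac{m\tau^2}2-d\tau^2+d\tau\langle y,y'\rangle\Big)\,\varphi(\langle y,y'\rangle).
\end{equation}
Then every cycle $\mathcal C$ of length $\ell\ge3$ satisfies $\E[\one_\G\prod_{ij\in\mathcal C}s(y_i,y_j)]\le(Cp\sqrt L\,\|\varphi\|_*)^\ell$.
\end{lemma}

\begin{proof}
Fix a good pair $(y,y')$, regarded as vectors in $\R^d$. Let $x$ be uniform on $\Sp^{d-1}$. We claim that
\[
\E\big[e^{d\tau\langle y+y',x\rangle}\varphi(\langle y,x\rangle)\varphi(\langle y',x\rangle)\big]\lesssim\|\varphi\|_*^2\,e^{d\tau^2|y+y'|^2/2}.
\]
For $k<d/2$, this is the bound on the moment generating function. For $k\ge d/2$, project $x$ onto the span of $y$ and $y'$. The density of the projection $\xi$, multiplied by $e^{d\tau\langle y+y',\xi\rangle}$, is at most $Cd\,e^{d\tau^2|y+y'|^2/2}$, by completing the square. For any good pair, the Gram matrix of $y,y'$ is $\frac kd\mathrm{Id}+O(B/\sqrt d)$. Here its determinant is bounded below, so changing variables to $(\langle y,\xi\rangle,\langle y',\xi\rangle)$ proves the claim.

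By \eqref{eq:range} and \eqref{eq:tau}, we have $d\tau^2|y+y'|^2/2=k\tau^2+O(LB/\sqrt d)=k\tau^2+O(1)$. Since $k+m=d$, the vector $y''$ of the first $k$ coordinates of $x$ satisfies
\[
\E\big[s(y,y'')s(y'',y')\big]\lesssim\|\varphi\|_*^2\,e^{-d\tau^2}\lesssim\big(p\sqrt L\,\|\varphi\|_*\big)^2.
\]
The same calculation with one vector gives $\E s(y,y'')\lesssim p\sqrt L\,\|\varphi\|_*$ for every $y$; this expectation is zero if $y$ violates the condition on its radius.

On $\G$, the two neighbors of a vertex of $\mathcal C$ form a good pair. Integrate out that vertex using the first estimate. Then integrate out the remaining path from one end using the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
We pass from $P_0$ to $P_{d-m_0}$ one coordinate at a time, and then to $P_d$ in one step.

\paragraph{Steps with $m>m_0$.}
Consider a good pair, and write $t=t_{ij}$, $Y=\langle y_i,y_j\rangle$ and $\epsilon=B/\sqrt m\le K_1^{-1/2}$. Put
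\[
X:=\frac d{\sqrt m}(\tau-Y),\qquad X_0:=\tau\sqrt m,\qquad Z:=X-X_0 .
\]
Then $X=\sqrt m\,t\cdot\frac dmr_ir_j$, and the last factor lies in $[1-\epsilon,1+\epsilon]$. For large $K_1$, the exponent in Lemma~\ref{lem:sedge} is therefore at most $-X^2/2+C'\epsilon X^2$, with $C'$ absolute. We have
\[
-\frac{X^2}2=\frac{m\tau^2}2-d\tau^2+d\tau Y-\frac{Z^2}2,\qquad C'\epsilon X^2\le2C'\epsilon X_0^2+2C'\epsilon Z^2\le O(1)+\frac{Z^2}8 .
\]
Here we used $\epsilon X_0^2\lesssim BL/\sqrt d\le1$ and fixed $K_1$ so large that $2C'\epsilon\le1/8$. Also $1+\sqrt m|t|\lesssim(1+|X_0|)(1+|Z|)$. So $\|\eta\|_{L^2(\mu)}$ is bounded by the kernel \eqref{eq:envelope} with
\[
\varphi(Y)=C\,\frac{1+|\tau|\sqrt m}m\,e^{-Z^2/4}.
\]
This Gaussian profile has width $\sqrt m/d$. In both cases of the definition of $\|\varphi\|_*$, we get
\[
p\sqrt L\,\|\varphi\|_*\lesssim p\sqrt L\cdot\frac{1+|\tau|\sqrt m}m\sqrt{\frac md}\lesssim\sigma_m .
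\]
Lemma~\ref{lem:scycle} and Corollary~\ref{cor:step} give $\He(P_k,P_{k+1})\lesssim(n\sigma_m)^{3/2}+n\sqrt{\beta_0}$.

\paragraph{The last step.}
Let $m=m_0$ and $k=d-m_0\ge d/2$. Now use the whole vector $\zeta_i$ as the latent variable, so that $w_{ij}(\zeta,\zeta')=\one\{\langle\zeta,\zeta'\rangle\ge t_{ij}\}$. Condition \eqref{eq:hom} again holds. By Lemma~\ref{lem:weak}(i), we may take $\eta_{ij}=\one\{|t_{ij}|\le1\}$ and $\beta_{ij}=0$.

For a good pair, $|t_{ij}|\le1$ implies $|Y-\tau|\le2m_0/d$. In that case $|d\tau(Y-\tau)|\lesssim B^2\sqrt{L/d}\le1$, by \eqref{eq:range}. Hence $\eta_{ij}$ is bounded by the kernel \eqref{eq:envelope} with $\varphi(Y)=C\,\one\{|Y-\tau|\le2m_0/d\}$, for which $p\sqrt L\,\|\varphi\|_*\lesssim aB^2$. By \eqref{eq:logs} and $\delta\le1$,
\[
B^4\lesssim\log^2n+\log^2d\lesssim npL^2+d^{1/3}\lesssim Ld^{1/3}.
\]
It follows that
\[
(naB^2)^2=\frac{(np)^2LB^4}d\lesssim\frac{(npL)^2}{d^{2/3}}=\delta^{2/3}.
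\]
Lemma~\ref{lem:scycle} and Corollary~\ref{cor:step} give $\He(P_{d-m_0},P_d)\lesssim\sqrt\delta+n\sqrt{\beta_0}$.

\paragraph{Summing the steps.}
By the triangle inequality, \eqref{eq:sum} and $\delta\gtrsim1/d$,
\[
\TV(P_0,P_d)\le\He(P_0,P_d)\lesssim\sqrt\delta+nd\sqrt{\beta_0}\lesssim\sqrt\delta.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AB} E.~Abbe and E.~Boix-Adser\`a. An information-percolation bound for spin synchronization on general graphs. arXiv:1806.03227, 2018.

\bibitem{BGPS} S.~Baguley, A.~G\"obel, M.~Pappik and L.~Schiller. Testing thresholds and spectral properties of high-dimensional random toroidal graphs via Edgeworth-style expansions. \emph{COLT}, 2025. arXiv:2502.18346.

\bibitem{BR} R.~R. Bahadur and R.~Ranga Rao. On deviations of the sample mean. \emph{Ann. Math. Statist.} 31, 1960.

\bibitem{BB} K.~Bangachev and G.~Bresler. Detection of $L_\infty$ geometry in random geometric graphs: suboptimality of triangles and cluster expansion. \emph{COLT}, 2024. arXiv:2310.14501.

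\bibitem{BG} S.~G. Bobkov and F.~G\"otze. Exponential integrability and transportation cost related to logarithmic Sobolev inequalities. \emph{J. Funct. Anal.} 163, 1999.

\bibitem{BBN} M.~Brennan, G.~Bresler and D.~Nagaraj. Phase transitions for detecting latent geometry in random graphs. \emph{Probab. Theory Related Fields} 178, 2020.

\bibitem{BDER} S.~Bubeck, J.~Ding, R.~Eldan and M.~Z. R\'acz. Testing for high-dimensional geometry in random graphs. \emph{Random Structures Algorithms} 49, 2016.

\bibitem{DG} S.~Dasgupta and A.~Gupta. An elementary proof of a theorem of Johnson and Lindenstrauss. \emph{Random Structures Algorithms} 22, 2003.

\bibitem{DGLU} L.~Devroye, A.~Gy\"orgy, G.~Lugosi and F.~Udina. High-dimensional random geometric graphs and their clique number. \emph{Electron. J. Probab.} 16, 2011.

\bibitem{Du1} H.~Du, C.~Mao, N.~Sun, Y.~Wu and J.~Xu. Resolution of the detection threshold conjecture for random geometric graphs in the $d>n$ regime. arXiv:2607.02013, 2026.

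\bibitem{Du2} H.~Du, C.~Mao, N.~Sun, Y.~Wu and J.~Xu. Sharp detection thresholds for random geometric graphs with polynomial average degrees. arXiv:2610.08517, 2026.

\bibitem{ES} W.~S. Evans and L.~J. Schulman. Signal propagation and noisy circuits. \emph{IEEE Trans. Inform. Theory} 45, 1999.

\bibitem{FGKS} T.~Friedrich, A.~G\"obel, M.~Katzmann and L.~Schiller. Cliques in high-dimensional geometric inhomogeneous random graphs. \emph{SIAM J. Discrete Math.} 38, 2024.

\bibitem{HMS} Z.~Hunter, A.~Milojevi\'c and B.~Sudakov. Distinguishability threshold for random geometric graphs. arXiv:2607.22480, 2026.

\bibitem{Led} M.~Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.

\bibitem{LMSY} S.~Liu, S.~Mohanty, T.~Schramm and E.~Yang. Testing thresholds for high-dimensional sparse random geometric graphs. \emph{STOC}, 2022. arXiv:2111.11316.

\bibitem{MW} C.~Mao and T.~L.~H. Wee. Optimal detection of geometry in random graphs and kernel matrices at critical thresholds. arXiv:2610.15272, 2026.

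\bibitem{PW} Y.~Polyanskiy and Y.~Wu. Application of information-percolation method to reconstruction problems on graphs. arXiv:1806.04195, 2018.

\bibitem{TaoVu} T.~Tao and V.~Vu. \emph{Additive Combinatorics}. Cambridge University Press, 2006.
\end{thebibliography}

\appendix
\section{Deferred Proofs from Section~\ref{sec:tilt}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:anti}]
Esseen's concentration inequality \cite[Lemma~7.17]{TaoVu} states that a random vector $S\in\R^\ell$ lies in any given unit cube with probability at most $C_\ell\int_{|\xi|\le1/4}|\E e^{i\langle\xi,S\rangle}|\,d\xi$. Let $X$ be one summand and $X'$ an independent copy. For $|\xi|\le1/4$, we have $|\langle\xi,X-X'\rangle|\le1$, and so
\[
|\E e^{i\langle\xi,X\rangle}|^2=\E\cos\langle\xi,X-X'\rangle\le1-\tfrac14\E\langle\xi,X-X'\rangle^2\le e^{-c|\xi|^2/2}.
\]
The integral is thus at most $\int_{\R^\ell}e^{-cm|\xi|^2/4}\,d\xi=O_c(m^{-\ell/2})$.
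\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
(i) For $|\theta|\le K$, the tilted summands are bounded and their variance is bounded below. By the Berry--Esseen theorem, there is an integer $R=R(K,q)$ with the following property for all large $j$: every interval of length $R$ within distance $2K\sqrt j$ of $j\Lambda'(\theta)$ contains $S_j$ with tilted probability $\gtrsim j^{-1/2}$.

A tilted summand has density bounded below on $J$. So the sum of the last $R+3$ summands has density bounded below on a fixed interval $J''$ of length $R+1$. The set $\{y:J'-y\subseteq J''\}$ is an interval of length at least $R$ at distance $O(R)$ from $J'$. It contains $S_{m-R-3}$ with tilted probability $\gtrsim m^{-1/2}$. On that event, $S_m\in J'$ with conditional probability $\gtrsim1$.

(ii) For $\theta\ge0$,
\[
\Psi_m(t)=e^{-m\psi(\theta)}\,\E_\theta\big[e^{-\theta(S_m-t)}\one\{S_m\ge t\}\big].
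\]
The expectation is at most $1$. Cut $[t,\infty)$ into intervals of length $1/2$. Each has tilted probability $\lesssim m^{-1/2}$ by Lemma~\ref{lem:anti}, and each of the first $\lfloor\sqrt m\rfloor$ has tilted probability $\gtrsim m^{-1/2}$ by (i). Summing the geometric series shows that the expectation is $\asymp1/(1+\theta\sqrt m)$. The lower tail for $\theta\le0$ is treated in the same way.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:threshold}]
If $\tau\le0$, take $\theta=0$. Then $p\ge\Psi_d(0)\gtrsim1$. Also $|\tau|\lesssim\sqrt d$, by Chebyshev's inequality and $p\le1-\varepsilon$.

If $\tau>0$, choose $\theta>0$ with $d\Lambda'(\theta)=\tau$. This is possible because $p>0$ forces $\tau<d\sup J$. Chernoff's bound gives $d\psi(\theta)\le\log(1/p)\le4d$. Now $\psi(\theta)$ is the relative entropy of the tilted law of $g(U)$ with respect to the original law. It tends to infinity with $\theta$, since the tilted law concentrates near $\sup J$, where the original law has no atom. Hence $\theta=O(1)$, and $\psi(\theta)\asymp\theta^2$ because $\psi'(\theta)=\theta\Lambda''(\theta)$.

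Lemma~\ref{lem:local}(ii) gives $p\asymp e^{-d\psi(\theta)}/(1+\theta\sqrt d)$. Together with Chernoff's bound, this yields $L\asymp1+d\theta^2$. Therefore $\theta\lesssim\sqrt{L/d}$ and $e^{d\Lambda(\theta)-\theta\tau}=e^{-d\psi(\theta)}\asymp p\sqrt L$.
\end{proof}

\end{document}
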